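\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\GL{\mathrm{GL}}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\End{\mathrm{End}}
\def\Rep{\mathrm{Rep}}
\def\Spec{\mathrm{Spec}\,}
\def\IndCoh{\mathrm{IndCoh}}
\def\Eis{\mathrm{Eis}}
\def\Fr{\mathrm{Fr}}
\def\Tr{\mathrm{Tr}}
\def\RG{\mathrm{R}\Gamma}
\def\Fl{\overline{\mathbb F}_\ell}
\def\cX{\mathcal X}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cH{\mathcal H}
\def\cW{\mathcal W}
\def\cI{\mathcal I}
\def\cF{\mathcal F}
\def\cM{\mathcal M}
\def\VV{\mathbb V}
\def\fa{\mathfrak a}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Local coefficients and categorical local Langlands in families}
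\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field and $\ell\neq p$ a prime. We prove that the derived category of smooth representations of $\GL_n(F)$, with integral $\ell$-adic or mod $\ell$ coefficients, embeds fully faithfully into ind-coherent sheaves on the stack of Langlands parameters. There is no restriction on $n$, $p$ or $\ell$. For an arbitrary quasi-split group we prove the same for the subcategory generated by the universal principal series. We also give a general criterion, in terms of gamma factors, for local Langlands in families to lift to such an embedding. The proof reconstructs both categories from local coefficients in families.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Local Langlands in families}
Let $F/\mathbb Q_p$ be a finite extension with residue cardinality $q$, let $\ell\neq p$ be a prime, and put $\Lambda=W(\Fl)[\sqrt q,\mu_4]$. A quasi-split reductive group $G$ over $F$ gives two commutative $\Lambda$-algebras. One is the endomorphism ring $E_G$ of a Gelfand--Graev representation $\Gamma_G$. The other is the ring $R_G$ of functions on the stack $\cX_G$ of Langlands parameters.

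Dat--Helm--Kurinczuk--Moss \cite{DHKM3} conjecture that the local Langlands correspondence comes from an isomorphism $R_G\simeq E_G$. For $\GL_n(F)$ this is a theorem of Helm and Helm--Moss \cite{H1,H2,HM}, which settled a conjecture of Emerton--Helm \cite{EH}. With a view to other groups, Girsch--Kurinczuk \cite{GK} have constructed Shahidi's local coefficients over the rings $E_M$, for Levi subgroups $M$, and proved that they are invertible.

\subsection{The categorical conjecture}
The isomorphism $E_G\simeq R_G$ should be the effect of a functor on the endomorphisms of a single object. Hellmann \cite{Hel}, Ben-Zvi--Chen--Helm--Nadler \cite{BZCHN}, Zhu \cite[\S4.5]{Zhu1} and Fargues--Scholze \cite{FS} conjecture that the derived category of smooth representations of $G$ embeds into $\IndCoh(\cX_G)$. The embedding should take $\Gamma_G$ to the structure sheaf, and parabolic induction $i_P$ to the pull-push functor $\Eis_P$ along $\cX_M\leftarrow\cX_P\rightarrow\cX_G$. In \cite{Zhu1,FS} the conjecture is made with integral coefficients. We prove it in this form for general linear groups.

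\begin{thm}[Section \ref{secGL}]\label{A}
Let $G=\GL_n(F)$ and let $\Lambda'$ be a Noetherian $\Lambda$-algebra, for example $\Lambda$ or $\Fl$. There is a continuous, fully faithful functor
\[\Psi_G\colon D(\Rep_{\Lambda'}(G))\longrightarrow\IndCoh(\cX_{G,\Lambda'}),\]
and likewise for every Levi subgroup of $G$, with the following properties.
\begin{enumerate}
\item It takes finitely generated projective representations to coherent complexes.
\item (Whittaker normalization) We have $\Psi_M(\Gamma_M)\simeq\cO$ for every Levi subgroup $M$, and on endomorphisms this is the Helm--Moss isomorphism.
\item (Parabolic induction) We have $\Psi_G\circ i_P\simeq\Eis_P\circ\Psi_M$ for every parabolic subgroup $P=MN$.
\end{enumerate}
For $\Lambda'=\Lambda$, if $(\Psi'_M)$ is any family of continuous $\Lambda$-linear functors satisfying (2) and (3), then $\Psi'_G\simeq\Psi_G$.
\end{thm}

Thus all extension groups between smooth $\ell$-modular representations of $\GL_n(F)$ can be computed on the Galois side. The integral Hecke algebra of any pro-$p$ open subgroup is the derived endomorphism ring of a coherent complex on $\cX_G$.

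\subsection{Quasi-split groups}
Put $\cS_P=\Eis_P(\cO)$. For a Borel subgroup $B=TU$ this is the coherent Springer sheaf.

\begin{thm}[Section \ref{secPS}]\label{B}
Let $G$ be any quasi-split group and $\ell\neq p$ any prime. The localizing subcategory of $D(\Rep_\Lambda(G))$ generated by $C_c^\infty(U\backslash G,\Lambda)$ embeds fully faithfully into $\IndCoh(\cX_G)$, and the generator goes to $\cS_B$. If $G$ is unramified, with pro-$p$ Iwahori subgroup $I^+$, then the tame summand of $\cS_B$ satisfies
\[\RHom(\cS_B^{\mathrm{tame}},\cS_B^{\mathrm{tame}})\simeq\End_G(\Lambda[G/I^+]).\]
\end{thm}

The last isomorphism was conjectured by Zhu \cite[\S4.4]{Zhu1}. Both theorems are cases of Theorem \ref{main}, which also contains the following implication.

\begin{thm}[Theorem \ref{main}]\label{C}
Let $G$ be quasi-split with $\ell\nmid|\pi_1(\widehat G)_{\mathrm{tors}}|$. Suppose given isomorphisms $R_M\simeq E_M$ for all Levi subgroups $M$, compatible with constant terms and with the Weyl group. Suppose that, on generic supercuspidal representations, Shahidi's local coefficients have the same zeros and poles as the corresponding Artin gamma factors. Then the localizing subcategory generated by the representations $i_P\Gamma_M$ embeds fully faithfully into $\IndCoh(\cX_G)$, and $i_P\Gamma_M$ goes to $\cS_P$.
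\end{thm}

\subsection{Local coefficients and adjointable operators}
Write $(A_P,Z_M)$ for either $(i_P\Gamma_M,E_M)$ or $(\cS_P,R_M)$. On both sides $\Hom(A_G,A_P)$ and $\Hom(A_P,A_G)$ are free of rank one over $Z_M$. Composition therefore defines a $Z_G$-valued bilinear form on $Z_M$, and this form is
\[(x,y)\mapsto\Tr(\gamma_P\,xy)\]
for a rational function $\gamma_P$. On the automorphic side $\gamma_P$ is, up to a unit, the inverse of Shahidi's local coefficient. On the Galois side it is the inverse Jacobian of $\cX_P\to\cX_G$, which has the divisor of an inverse Artin gamma factor.

We show in Theorem \ref{adj} that, on each side, \emph{the morphisms $A_P\to A_Q$ are exactly the linear maps $Z_M\to Z_{M'}$ which have an adjoint for these forms}. So the rings $Z_M$ and the functions $\gamma_P$ determine the category. The invertibility theorem of \cite{GK} is what makes this description integral on the automorphic side. We use no theory of types, no reduction to unipotent blocks, and no form of Bezrukavnikov's equivalence.

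\subsection{Earlier work}
With coefficients in a field of characteristic zero, the embedding for $\GL_n$ and the Iwahori case of Theorem \ref{B} for split groups are due to \cite{BZCHN}. Zhu \cite{Zhu2} proved a tame categorical correspondence over $\overline{\mathbb Q}_\ell$, and its unipotent part over $\Fl$ for $\ell$ large. Building on this, Helm--Solleveld--Xu \cite{HSX} treat the generic Bernstein blocks of many quasi-split groups in characteristic zero. Dat--Fintzen \cite{DF} obtain an embedding for $\GL_n$ over $\Fl$ when $p>n$ and Zhu's theorem applies to $\ell$. Hansen--Mann \cite{HaMa} prove the conjecture of \cite{FS} for $\GL_n$ over $\overline{\mathbb Q}_\ell$, assuming a compatibility with Eisenstein series.

Several ideas below are borrowed. Studying projective objects through $\Hom(A_G,-)$ follows Soergel \cite{Soe}. Our description of morphisms extends the residue description of affine Hecke algebras in \cite{GKV}. The weight argument of Section \ref{secEis} is of the kind used for $\Theta$-stratifications \cite{HL}. The polynomial in Lemma \ref{sep} is the one used to construct intertwining operators in \cite{Wal,Dat05,MT}.

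We do not treat the other strata of $\mathrm{Bun}_G$, and we do not show that $\cS_P$ is concentrated in degree zero. Nor do we compare $\Psi_G$ with the spectral action of \cite{FS}, beyond the uniqueness statement in Theorem \ref{A}.

\section{Preliminaries}

\subsection{Notation}
Let $\varpi$ be a uniformizer of $\Lambda$ and $k$ its residue field. Let $K$ be an algebraic closure of $\Lambda[1/\ell]$, identified with $\mathbb C$ so that $\sqrt q>0$. A subscript $K$ denotes extension of scalars. Class field theory sends uniformizers to geometric Frobenius elements.

Fix an $F$-pinning of $G$ with Borel subgroup $B=TU$. We use the same letter for a group and its $F$-points. All Levi and parabolic subgroups contain $T$, and ``$P=MN\subset L$'' means that $P$ is a parabolic subgroup of the Levi subgroup $L$. Its opposite is $\overline P$.

Let $W_M$ be the relative Weyl group of $M$, let $\widehat A_M=Z(\widehat M)^{W_F,\circ}$, and let $\fa_M=X^*(\widehat A_M)\otimes\mathbb R$. We view $\fa_M$ as the subspace of $\fa_T$ spanned by the cocharacters of the split centre of $M$, and fix a $W_G$-invariant inner product on $\fa_T$. Let $\Sigma(M)$ be the set of reduced roots of the split centre of $M$ in $G$. Each $\alpha\in\Sigma(M)$ gives a Levi subgroup $M_\alpha$ with $\fa_{M_\alpha}=\ker\alpha$, and a maximal parabolic subgroup $P_\alpha\subset M_\alpha$ with Levi factor $M$. For $P=MN\subset L$, let $\nu_P\in\fa_M$ be the sum of the coroots of the absolute roots in $N$. It is orthogonal to $\fa_L$, and its stabilizer in $W_L$ is $W_M$.

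We write $\widehat P\subset\widehat L$ for the parabolic subgroup with Levi factor $\widehat M$ which is \emph{opposite} to the usual dual of $P$. Then $V_P=\widehat{\mathfrak l}/\widehat{\mathfrak p}$ is the representation of ${}^LM$ occurring in the Langlands--Shahidi method.

\subsection{Gelfand--Graev representations}
Fix a non-trivial character $\psi\colon F\to\Lambda^\times$. With the pinning it defines a Whittaker datum for each standard Levi subgroup. If $w\in W_G$ conjugates one standard Levi subgroup to another, it preserves the conjugacy class of this datum, because a Tits lift taking a simple root to a simple root respects the pinned root vectors. By transport of structure we obtain a compactly induced Gelfand--Graev representation $\Gamma_M$ of every Levi subgroup $M$. Put $E_M=\End_M(\Gamma_M)$.

Let $i_P$ and $r_P$ be normalized induction and restriction. We use the following facts.
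\begin{itemize}
\item The bounded depth summands of $\Gamma_M$ are finitely generated and projective, and $r_P\Gamma_L\simeq\Gamma_M$. In bounded depth, $\Hom(\Gamma_M,-)$ is the functor of Whittaker coinvariants. See \cite[Proposition 3.2, Lemma 3.3]{GK}.
\item The functor $i_P$ is left adjoint to $r_{\overline P}$, with unit given by the open Bruhat cell. A finitely generated representation is admissible over the Bernstein centre. See \cite{DHKM2}.
\end{itemize}

\subsection{Stacks of Langlands parameters}
We refer to \cite{DHKM1}, \cite[\S3]{Zhu1} and \cite[Chapter VIII]{FS}. Let $\cW$ be the quotient of a discretized Weil group by an open normal subgroup of wild inertia which acts trivially on $\widehat G$. It is an extension of $\langle\Fr,s\mid\Fr\,s\,\Fr^{-1}=s^q\rangle$ by a finite $p$-group $\Pi$.

For a smooth Galois-stable subgroup $H\subset\widehat G$, let $X_H$ be the derived affine scheme of cocycles $\cW\to H$. Put
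\[\cX_H=X_H/H=(BH)^{h\cW},\]
the stack of homotopy fixed points. We write $\cX_M$ and $\cX_P$ when $H=\widehat M$ or $\widehat P$.

A representation $V$ of $H\rtimes\cW$ gives a vector bundle on $\cX_H$ with an action of $\cW$. Let $\Phi$ and $\sigma$ be the actions of $\Fr$ and $s$ on $V^\Pi$, and put $n_\sigma=1+\sigma+\dots+\sigma^{q-1}$. The cohomology of $\cW$ with values in $V$ is computed by
\begin{equation}\label{cx}
C^\bullet(V)=\Big[V^\Pi\xrightarrow{(\sigma-1,\ \Phi-1)}V^\Pi\oplus V^\Pi\xrightarrow{(\Phi-n_\sigma,\ 1-\sigma^q)}V^\Pi\Big].
\end{equation}
The tangent complex of $\cX_H$ is $C^\bullet(\mathfrak h)[1]$. Explicitly, pull $\cW$ back to the free group on $\Fr$ and $s$. The corresponding stack is smooth, with tangent complex the first two terms of \eqref{cx}. The relator is a section of the centralizer of $\Pi$, which is a smooth group scheme, and $\cX_H$ is the derived locus where this section equals $1$. Its normal bundle is the third term. So $\cX_H$ is quasi-smooth of dimension zero over $\Lambda$, and cancelling the four copies of $\det\mathfrak h^\Pi$ trivializes its dualizing complex:
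\begin{equation}\label{omega}
\omega_{\cX_H}\simeq\cO_{\cX_H}.
\end{equation}

For a Levi subgroup $M$, the scheme $X_M$ is classical, reduced and flat over $\Lambda$. Put $R_M=\cO(X_M)^{\widehat M}$. We call $M$ \emph{good} if $\ell\nmid|\pi_1(\widehat M)_{\mathrm{tors}}|$. Tori and products of general linear groups are good, and so is any Levi subgroup of a good one. By \cite[Theorems VIII.0.2, VIII.3.6]{FS},
\begin{equation}\label{van}
\RG(\cX_M,\cO)=R_M\quad\text{if $M$ is good.}
\end{equation}
For arbitrary $M$ this holds after tensoring with $K$.

As $\cW$ grows, the stacks $\cX_G$ form an increasing union of open and closed substacks. For the union, $\IndCoh(\cX_G)$ means the ind-completion of the category of bounded coherent complexes with quasi-compact support. All functors on sheaves are derived.

\subsection{The two families of rings}
Until Section \ref{secmain} we work at a fixed level. That is, we fix $\cW$, and we replace each $\Gamma_M$ by its summand of depth at most some fixed bound. Let $Z_M$ denote either $E_M$ for all $M$, or $R_M$ for all $M$. There are \emph{constant term} maps $Z_L\to Z_M$ for $M\subset L$, given by $r_P$ or by pullback, and conjugation maps $Z_M\simeq Z_{{}^wM}$.

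\begin{lemma}\label{rings}
\leavevmode
\begin{enumerate}
\item The $\Lambda$-algebras $Z_M$ are finitely generated, flat and reduced. The constant term maps are finite.
\item Compatibly with constant terms and conjugation,
\[\Spec Z_{L,K}=\Big(\coprod_{M\subset L}\mathrm{Cusp}_M\Big)\Big/W_L .\]
Here $\mathrm{Cusp}_M$ is the variety of generic supercuspidal representations of $M$, respectively of elliptic semisimple parameters for $M$. Its components, which we call cuspidal components, are orbits of $\widehat A_M$ with finite stabilizers.
\item Unramified twisting grades $Z_M$ by a lattice in $\fa_M$. Constant terms respect these gradings, via the orthogonal projections $\fa_M\to\fa_L$. For $P=MN\subset L$ there is a unit $z_P\in Z_M$ whose image in $Z_{M'}$ is homogeneous of degree $\nu_P$ for every $M'\subset M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $E_M$, part (1) follows from \cite[Lemma 3.3]{GK} and admissibility of $i_P\Gamma_M$ over the centre, and part (2) is the theorem of Bushnell--Henniart \cite{BH}. For $R_M$, part (1) is in \cite{DHKM1,DHKM2} and part (2) is \cite[\S6.3]{DHKM1}. In (3), take for $z_P$ the action of the value of $\nu_P$ at a uniformizer of $F$, respectively the determinant on $V_P$ of a lift of $\Fr$.
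\end{proof}

In particular the constant term does not depend on $P$. The ring $Z_{L,K}$ is normal, and $Z_{M,K}$ is a reflexive $Z_{L,K}$-module which is generically \'etale.

\section{Coherent Eisenstein series}\label{secEis}

\subsection{Weights}
A cocharacter $\lambda$ of $\widehat A_M$ acts trivially on $X_M$, so it splits every complex on $\cX_M$ into weight spaces.

\begin{lemma}\label{weights}
Let $H=H_u\rtimes\widehat M\subset\widehat G$, with $H_u$ smooth, unipotent and Galois-stable. Let $\lambda$ be a cocharacter of $\widehat A_M$ with positive weights on $\mathrm{Lie}(H_u)$. Let $\rho\colon\cX_H\to\cX_M$ and $\iota\colon\cX_M\to\cX_H$ be the natural maps.
\begin{enumerate}
\item If $\cF$ is a bounded below quasi-coherent complex of weight $0$ on $\cX_M$, then $\RG(\cX_M,\cF)\simeq\RG(\cX_H,\rho^*\cF)$.
\item If $\mathcal E$ is an almost perfect complex on $\cX_H$ and $\iota^*\mathcal E$ has positive weights, then $\RHom(\mathcal E,\cO)=0$.
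\end{enumerate}
\end{lemma}

\begin{proof}
The derived ring $S=\cO(X_H)$ is a colimit of the rings $\cO(H^n)$. It therefore has weights $\leq0$, and its weight zero part is $S_0=\cO(X_M)$. The map $\rho$ is quasi-smooth, so it has finite Tor dimension.

Let $C$ be a bounded below complex of $H$-modules with weights $\leq0$. The algebra $\cO(H_u)$ has weights $\leq0$, with $\Lambda$ in weight zero. The Hochschild complex then shows that the weight zero part of $\RG(H_u,C)$ is $C_0$. Hence $\RG(H,C)=\RG(\widehat M,C_0)$.

For (1), take $C=S\otimes_{S_0}\cF$. For (2), take $C=\RHom_S(\mathcal E,S)$. In graded $S$-modules, $S$ is the limit of its quotients $S/S_{<-j}$, whose successive subquotients are the $S_0$-modules $S_{-j}$. Each complex $\RHom_S(\mathcal E,S_{-j})=\RHom_{S_0}(\iota^*\mathcal E,S_{-j})$ has negative weights. So $C$ has negative weights, and $\RG(H,C)=0$.
\end{proof}

For $P=MN\subset L$ we have maps $\cX_M\xleftarrow{\rho}\cX_P\xrightarrow{\pi}\cX_L$, and $\pi$ is proper and schematic. Put
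\[\Eis_P=\pi_*\rho^*,\qquad \cS_P=\Eis_P(\cO).\]
The functor $\Eis_P$ preserves bounded coherent complexes, and is transitive by base change. We extend it to $\IndCoh$ by continuity. We have the unit map $\cO\to\cS_P$. By \eqref{omega} we have $\pi^!\cO\simeq\cO$, and hence a trace map $\cS_P\to\cO$.

\begin{lemma}\label{specadj}
Let $\cF$ be a bounded coherent complex on $\cX_M$ on which $\widehat A_M$ acts trivially. The unit and the trace induce isomorphisms
\[\Hom(\cO,\cF)\simeq\Hom(\cO,\Eis_P\cF),\qquad\Hom(\cF,\cO)\simeq\Hom(\Eis_P\cF,\cO).\]
\end{lemma}

\begin{proof}
The first is Lemma \ref{weights}(1). For the second, duality gives $\RHom(\Eis_P\cF,\cO)=\RG(\cX_P,\rho^*\cF^\vee)$, where $\cF^\vee$ is the derived dual. Apply the same lemma to $\cF^\vee$.
\end{proof}

\subsection{A geometric lemma}
Let $P$ and $Q$ be parabolic subgroups of $G$ with Levi factors $M$ and $M'$. For $w\in W_G$ put $M_w=M\cap{}^wM'$. The rings $R_M$ and $R_{M'}\simeq R_{{}^wM'}$ act on $R_{M_w}$ through constant terms.

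\begin{proposition}\label{geom}
The complex $\RHom(\cS_P,\cS_Q)$ has a finite filtration, compatible with the actions of $R_M$ and $R_{M'}$, with graded pieces
\[\RG(\cX_{M_w},\cO),\qquad w\in W_M\backslash W_G/W_{M'}.\]
If $P=Q$, the piece $w=1$ is the first step, and $1$ corresponds to the identity of $\cS_P$. If $M$ is good, the complex is concentrated in degree $0$.
\end{proposition}

\begin{proof}
Let $\mathcal Z=\cX_P\times_{\cX_G}\cX_Q$ be the derived fibre product, and let $\mathrm{pr}\colon\mathcal Z\to\cX_Q$ be the projection, which is proper. Adjunction, base change and \eqref{omega} give
\[\RHom(\cS_P,\cS_Q)=\RHom(\mathrm{pr}_*\cO_{\mathcal Z},\cO_{\cX_Q})=\RG(\mathcal Z,\omega_{\mathcal Z}).\]
Here $\omega_{\mathcal Z}=\mathrm{pr}^!\omega_{\cX_Q}$ is bounded below, and $R_M$ and $R_{M'}$ act through functions on $\mathcal Z$.

Homotopy fixed points commute with fibre products, so $\mathcal Z=(\widehat P\backslash\widehat G/\widehat Q)^{h\cW}$. We stratify it by Bruhat cells. Only the Galois-stable cells contribute. They are indexed by $W_M\backslash W_G/W_{M'}$, and have Galois-fixed representatives. The cell of $w$ is $BH$, where $H=\widehat P\cap{}^w\widehat Q$. So $\RG(\mathcal Z,\omega)$ is filtered by local cohomology complexes $\RG_{\cX_H}(\mathcal U,\omega)$, where $\mathcal U\subset\mathcal Z$ is open and $i\colon\cX_H\to\mathcal U$ is a closed immersion. We claim that the natural map
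\begin{equation}\label{claim}
\RG(\cX_H,\omega_{\cX_H})=\RHom(i_*\cO,\omega_{\mathcal U})\longrightarrow\RG_{\cX_H}(\mathcal U,\omega_{\mathcal U})
\end{equation}
is an isomorphism.

Let $\lambda$ be the sum of two Galois-fixed cocharacters defining $\widehat P$ and ${}^w\widehat Q$. We have $H=H_u\rtimes\widehat M_w$, and $\lambda$ is central in $\widehat M_w$. It has positive weights on $\mathrm{Lie}(H_u)$, and negative weights on $V=\widehat{\mathfrak g}/(\widehat{\mathfrak p}+{}^w\widehat{\mathfrak q})$. The cotangent complex of $i$ is $C^\bullet(V)^\vee[1]$, so its restriction to $\cX_{M_w}$ has positive weights.

Let $\cI$ be the fibre of $\cO_{\mathcal U}\to i_*\cO$. It is connective and almost perfect. We first check that $\iota^*i^*\cI$ has positive weights, which can be done at each field-valued point $y$ of $X_{M_w}$. The fibre of $i^*\cI[1]$ at $y$ is the augmentation ideal of the graded derived ring $\cO(y\times_{\mathcal U}\cX_H)$. This ring has $\pi_0=\kappa(y)$, and its cotangent complex at the augmentation has positive weights. Quillen's spectral sequence \cite[\S6]{Q} computes the augmentation ideal from the derived symmetric powers of positive degree of this cotangent complex. So the ideal has positive weights.

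Now consider the tower of derived tensor powers $\cI^{\otimes j}$. The cone of $\cI^{\otimes(j+1)}\to\cI^{\otimes j}$ is $i_*(i^*\cI)^{\otimes j}$. For $j\geq1$, Lemma \ref{weights}(2) and \eqref{omega} give
\[\RHom(i_*(i^*\cI)^{\otimes j},\omega_{\mathcal U})=\RHom((i^*\cI)^{\otimes j},\cO_{\cX_H})=0.\]
The source of \eqref{claim} is therefore $\varinjlim_j\RHom(\cO/\cI^{\otimes j},\omega_{\mathcal U})$, where we may replace $\omega_{\mathcal U}$ by its local cohomology along $\cX_H$. To prove the claim it remains to show that
\[\varinjlim_j\RHom(\cI^{\otimes j},\mathcal G)=0\]
for every bounded below complex $\mathcal G$ supported on $\cX_H$. This functor of $\mathcal G$ is left $t$-exact, and it commutes with filtered colimits of sheaves. By d\'evissage we may therefore assume that $\mathcal G=i_*\mathcal G'$. Then the transition maps vanish, because $i^*\cI\to\cO_{\cX_H}$ is null. This proves the claim.

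By \eqref{omega} and Lemma \ref{weights}(1), the source of \eqref{claim} is $\RG(\cX_{M_w},\cO)$. For $P=Q$ the closed stratum is the diagonal $\cX_P\to\mathcal Z$, whose class is the identity. The last assertion follows from \eqref{van}.
\end{proof}

\section{Local coefficients on both sides}

\subsection{A common notation}
Here and in Section \ref{secadj} we treat the following two settings together.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c c c}
\hline
& automorphic side & Galois side\\
\hline
$\mathcal C_M$ & finitely generated representations of $M$ & coherent complexes on $\cX_M$\\
& of the fixed bounded depth & with trivial action of $\widehat A_M$\\
$A_M$ & $\Gamma_M$ & $\cO$\\
$Z_M=\End(A_M)$ & $E_M$ & $R_M$\\
$I_P$ & $i_P$ & $\Eis_P$\\
\hline
\end{tabular}
\end{center}
On the automorphic side we call every Levi subgroup good. Put
\[A_P=I_PA_M,\qquad\cH(P,Q)=\Hom(A_P,A_Q),\qquad\VV=\Hom(A_L,-)\ \text{ on }\mathcal C_L.\]

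\begin{proposition}\label{common}
Let $P,Q\subset L$ have Levi factors $M,M'$.
\begin{enumerate}
\item There are morphisms $s_P\colon A_L\to A_P$ and $m_P\colon A_P\to A_L$ such that, for every $Y\in\mathcal C_M$, the maps $f\mapsto I_P(f)s_P$ and $f\mapsto m_PI_P(f)$ are isomorphisms
\[\VV Y\simeq\VV I_PY,\qquad\Hom(Y,A_M)\simeq\Hom(I_PY,A_L).\]
\item If $M$ is good, the bimodule $\cH(P,Q)$ has a filtration with graded pieces $Z_{M_w}$, for $w\in W_M\backslash W_L/W_{M'}$. If $P=Q$, its first step is $Z_M\cdot\mathrm{id}$, and corresponds to $w=1$. For arbitrary $M$ this holds over $K$.
\item For $w\in W_L$ there is an isomorphism $A_P\simeq A_{{}^wP}$ compatible with $Z_M\simeq Z_{{}^wM}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (3) is conjugation by a rational, respectively Galois-fixed, lift of $w$. On the Galois side, (1) and (2) are Lemma \ref{specadj} and Proposition \ref{geom}.

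On the automorphic side, (1) follows from the two adjunctions and from $r_P\Gamma_L\simeq\Gamma_M\simeq r_{\overline P}\Gamma_L$. For (2), write $\cH(P,Q)=\VV(r_{\overline P}i_Q\Gamma_{M'})$. The geometric lemma filters $r_{\overline P}i_Q\Gamma_{M'}$ by the representations $i_{M\cap{}^wQ}\Gamma_{M_w}$. For $P=Q$ the first step is the unit of the second adjunction. Apply the exact functor $\VV$ and use (1).
\end{proof}

The maps $s_P$ and $m_P$ are determined by (1) up to units of $Z_M$. We identify $\VV A_P$ with $Z_M$ by $x\mapsto xs_P$. Then $Z_L$ acts on it through the constant term.

\begin{definition}
Let $t_P\colon Z_M\to Z_L$ be the $Z_L$-linear map $x\mapsto m_Pxs_P$. The \emph{local coefficient} $\gamma_P$ is the unique rational function on $\Spec Z_{M,K}$ such that
\[t_P(x)=\Tr(\gamma_Px),\]
where $\Tr$ is the trace between total rings of fractions. It is well defined up to $Z_M^\times$.
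\end{definition}

If $P'\subset P$, we may take $s_{P'}=I_P(s_{P'\cap M})s_P$ and $m_{P'}=m_PI_P(m_{P'\cap M})$. With these choices,
\begin{equation}\label{trans}
t_{P'}=t_P\circ t_{P'\cap M},\qquad\gamma_{P'}=\gamma_P\,\gamma_{P'\cap M}.
\end{equation}

\subsection{Separating the Bruhat cells}
Call $x\in Z_M$ \emph{regular} if, for every $M'\subset M$, its images in $Z_{M'}$ and $Z_{M'}\otimes k$ are not zero divisors. A product is regular exactly when its factors are. Given $P=MN\subset L$, grade all the rings $Z_{M'}$ with $M'\subset M$ by $\langle-,\nu_P\rangle$. An element of $Z_M$ whose component of highest degree is a unit is regular.

\begin{lemma}\label{sep}
Suppose that $M$ is good. There is $b\in Z_M$, whose component of highest degree is a unit, such that $d=b\gamma_P$ lies in $Z_M$ and
\begin{equation}\label{factor}
d\cdot\mathrm{id}_{A_P}=\sum_jy_j\,s_P\,m_P\,x_j\qquad\text{for some }x_j,y_j\in Z_M.
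\end{equation}
For arbitrary $M$ this holds over $K$.
\end{lemma}

\begin{proof}
Put $z=z_P$ and $\nu=\nu_P$, and let $w\in W_L\setminus W_M$. On the piece $Z_{M_w}$ of $\cH(P,P)$, precomposition acts through the constant term $Z_M\to Z_{M_w}$. Postcomposition with $z$ acts by ${}^wz$, which is homogeneous of degree $\langle w\nu,\nu\rangle<\langle\nu,\nu\rangle$.

By Lemma \ref{rings}(1), ${}^wz$ is a root of a monic polynomial $p_w(Y)=Y^n+\sum_{j\geq1}a_jY^{n-j}$ over $Z_M$. Taking homogeneous components, we may assume that $a_j$ has degree $j\langle w\nu,\nu\rangle$. Then the highest component of $p_w(z)$ is the unit $z^n$.

Let $\beta\in Z_M\otimes Z_M$ be the product of the $p_w(1\otimes z)$ over the non-trivial double cosets. Here the coefficients lie in the first factor, which acts by precomposition. By Proposition \ref{common}(2), $\beta$ maps $\cH(P,P)$ into $Z_M\cdot\mathrm{id}$. Writing $\beta=\sum x_j\otimes y_j$ and applying it to $s_Pm_P$, we obtain \eqref{factor} for some $d\in Z_M$.

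Applying $\VV$ gives $dx=\sum y_j\Tr(\gamma_Px_jx)$ for all $x\in Z_M$. Over a geometric generic point of $Z_L$, the algebra $Z_M$ is a product of copies of a field. Comparing the diagonal entries of the two operators there gives $d=b\gamma_P$, with $b=\sum x_jy_j=\prod_wp_w(z)$.
\end{proof}

\subsection{The automorphic local coefficient}
Let $\tau$ be the generic $K$-representation of $M$ attached to a general point $x$ of $\Spec E_{M,K}$. Proposition \ref{common}(1) identifies both $\VV i_P\tau$ and $\VV i_{\overline P}\tau$ with the line $\VV\tau$.

\begin{proposition}\label{aut}
On the automorphic side, up to a unit of $E_M$, the value $\gamma_P(x)$ is the scalar by which the standard intertwining operator $J\colon i_P\tau\to i_{\overline P}\tau$ acts on $\VV\tau$. If $P$ is maximal in $L$, then $\gamma_P$ is a unit of $E_M$ times the inverse of Shahidi's local coefficient, and it is a quotient of two regular elements.
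\end{proposition}

\begin{proof}
Use the same isomorphism $r_{\overline P}\Gamma_L\simeq\Gamma_M$ to define $m_P$ and $s_{\overline P}$. Let $v$ be a basis of $\VV\tau$, and put $f=i_P(v)s_P$.

In the geometric lemma for $r_{\overline P}i_P\tau$, the open cell contributes $\tau$. Since $x$ is general, the other cells contribute different cuspidal supports. So $\tau\to r_{\overline P}i_P\tau$ has a unique retraction, and $J$ is its adjoint \cite[IV.1]{Wal}. On
\[\Hom(A_P,i_P\tau)=\VV(r_{\overline P}i_P\tau),\]
this retraction is the projection to the $x$-eigenspace of $E_M$, which is spanned by $i_P(v)$. The element $fm_P$ corresponds to $r_{\overline P}(f)$. Its projection is therefore $c\cdot i_P(v)$, where $Jf=c\cdot i_{\overline P}(v)s_{\overline P}$.

Choose $y\in E_{M,K}$ which equals $1$ at $x$, and vanishes to high order at the other points with the same image in $\Spec E_{L,K}$. It acts as the projection above. Hence
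\[\gamma_P(x)f=f\circ t_P(y)=fm_Pys_P=cf,\]
which is the first assertion.

Let $P$ be maximal; after conjugation it is standard. By \cite[Corollary 4.5]{GK}, the Jacquet integral generates the $E_M$-module of Whittaker functionals on a parabolic induction of $\Gamma_M$. So Shahidi's trivializations of the Whittaker lines differ from ours by units of $E_M$. Thus $\gamma_P=u\mathcal D$, where $u\in E_M^\times$ and $\mathcal D$ is the inverse of his local coefficient.

For $a\in E_{M'}$ with $M'\subset M$, let $a(X)\in E_{M'}[X^{\pm\epsilon}]$ be its twist by the universal power of the modulus character of $P$, normalized as in \cite[\S4.2]{GK}. Here $\epsilon$ is a fixed positive rational number, and $a\mapsto a(X)$ is the injective ring homomorphism which records the grading by $\langle-,\nu_P\rangle$, up to scale. By \cite[Theorem 4.15(1)]{GK}, $\mathcal D(X)$ is a unit in the ring obtained from $E_M[X^{\pm1}]$ by inverting the Laurent polynomials whose two extreme coefficients are units. With $b$ and $d$ as in Lemma \ref{sep}, we have
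\[d(X)=u(X)\,b(X)\,\mathcal D(X).\]
Let $S=E_{M'}$ or $E_{M'}\otimes k$. Neither $b(X)$ nor any of the inverted polynomials is a zero divisor in $S[X^{\pm\epsilon}]$, so neither is $d(X)$. If $da=0$ with $a\in S$, then $d(X)a(X)=0$, and so $a=0$. Hence $d$ is regular.
\end{proof}

\subsection{The Galois local coefficient}

\begin{proposition}\label{gal}
On the Galois side,
\begin{equation}\label{jac}
\gamma_P=\pm\frac{\det(\Phi-n_\sigma\mid V_P^\Pi)}{\det(\Phi-1\mid V_P^\Pi)},
\end{equation}
with a sign which is locally constant on $\Spec R_M$. Both determinants are regular elements of $R_M$. At a general semisimple parameter $\phi$ over $K$,
\begin{equation}\label{artin}
\gamma_P(\phi)=\pm\frac{\det(\Phi-q\mid V_P^{I_F})}{\det(\Phi-1\mid V_P^{I_F})}.
\end{equation}
In particular $\gamma_P$ has the same divisor as $\phi\mapsto\gamma(0,V_P\circ\phi,\psi)^{-1}$.
\end{proposition}

\begin{proof}
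The weights of $V_P$ pair positively with $\nu_P$. So both determinants in \eqref{jac} have highest component $\det(\Phi\mid V_P^\Pi)$, which is a unit.

Let $\phi\in X_L(K)$ be a general point of a cuspidal component of a Levi subgroup $M_0$. The fibre of $\pi\colon\cX_P\to\cX_L$ at $\phi$ consists of the conjugates of $\widehat P$ normalized by $\phi$. Embed the flag variety equivariantly in the projective space of a representation of ${}^LL$. As $\phi$ is general, $\phi(\Fr)$ has disjoint spectra on the different weight spaces of $\widehat A_{M_0}$. So a parabolic subgroup normalized by $\phi$ contains $\widehat A_{M_0}$. It meets $\widehat M_0$ in a parabolic subgroup normalized by $\phi$, and hence contains $\widehat M_0$, because $\phi$ is elliptic. It is therefore Galois-stable.

The fibre thus consists of the groups ${}^w\widehat P$ with $w\in W_L/W_M$ and ${}^wM\supset M_0$. By Lemma \ref{rings}(2), these correspond bijectively to the points of $\Spec R_{M,K}$ above $\phi$. At each of them the determinants in \eqref{jac} are non-zero, so the relative tangent complex $C^\bullet(V_P)$ is acyclic. Hence $\pi$ is finite \'etale near $\phi$. Moreover $\cX_L$ is smooth near $\phi$: an elliptic parameter has an unramified twist with finite image, and there $H^2(C^\bullet(\widehat{\mathfrak l}))=0$.

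Near $\phi$, the trace $\pi_*\omega\to\omega$ is therefore the sum over the fibre. So $\gamma_P$ is the ratio of the trivialization \eqref{omega} of $\omega_{\cX_P}$ to the pullback of that of $\omega_{\cX_L}$. Both come from termwise cancellation in \eqref{cx}, so this ratio is the determinant of the acyclic complex $C^\bullet(V_P)$, up to a sign depending only on ranks. This complex has a subcomplex $\Phi-n_\sigma$ in degrees $1$ and $2$, with quotient $\Phi-1$ in degrees $0$ and $1$. This gives \eqref{jac}.

At a semisimple $K$-point, $V_P^\Pi=V_P^{I_F}\oplus(\sigma-1)V_P^\Pi$. We have $(\Phi-n_\sigma)(\sigma-1)=(\sigma^q-1)(\Phi-1)$, and on the second summand $\sigma-1$ and $\sigma^q-1$ are invertible and conjugate. That summand therefore contributes $1$, which gives \eqref{artin}. Up to an invertible function, \eqref{artin} is $L(0,V_P\circ\phi)/L(1,V_P^\vee\circ\phi)$.
\end{proof}

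\subsection{Common properties}
Let $\Omega$ be a cuspidal component of a Levi subgroup $M_0$. For $\alpha\in\Sigma(M_0)$, let $\gamma_\alpha$ be the restriction of $\gamma_{P_\alpha}$ to $\Omega$.

\begin{proposition}\label{props}
The following hold on both sides.
\begin{enumerate}
\item Every $\gamma_P$ is a quotient of two regular elements.
\item If $P=MN\subset L$ and $M\supset M_0$, the pullback of $\gamma_P$ to $\Omega$ has the same divisor as $\prod\gamma_\alpha$, where $\alpha$ runs over the roots in $\Sigma(M_0)$ which occur in $N$.
\item The divisor of $\gamma_\alpha$ is supported on finitely many orbits of $\widehat A_{M_\alpha}$.
\item The functions $\gamma_\alpha$ and $\gamma_{-\alpha}$ do not vanish along a common divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Propositions \ref{aut} and \ref{gal} and from \eqref{trans}. On the Galois side, (2) and (3) are visible in \eqref{artin}. On the automorphic side, \eqref{trans} reduces (2) to the case $M=M_0$. Then it follows from Proposition \ref{aut} and the factorization of $J$ into operators induced from the groups $M_\alpha$ \cite[IV.1]{Wal}. Part (3) holds because the intertwining operator for $M_\alpha$ commutes with twisting by unramified characters of $M_\alpha$.

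For (4), choose a base point of $\Omega$ which is a unitary representation, respectively a parameter with finite image. The points of $\Omega$ then have a real part, and we consider its coordinate along $\alpha$. On the Galois side, \eqref{artin} shows that this coordinate is positive at every zero of $\gamma_\alpha$. On the automorphic side the same holds by \cite[Theorem 3.5, Proposition 7.3]{Sh90}. Indeed, for a unitary generic supercuspidal $\tau$, the inverse local coefficient is a monomial in $q^{-s}$ times a product of terms $L(js,\tau,r_j)/L(1-js,\tau,r_j^\vee)$, and these $L$-functions have their poles on the imaginary axis. By symmetry, the coordinate is negative at every zero of $\gamma_{-\alpha}$.
\end{proof}

\section{Morphisms as adjointable operators}\label{secadj}

Let $P$ and $Q$ be parabolic subgroups of $G$ with Levi factors $M$ and $M'$.

\begin{definition}
A $Z_{G,K}$-linear map $f\colon Z_{M,K}\to Z_{M',K}$ is \emph{adjointable} if, for every $y\in Z_{M',K}$, there is $f^*(y)\in Z_{M,K}$ such that
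\[t_Q(y\,f(x))=t_P(f^*(y)\,x)\qquad\text{for all }x\in Z_{M,K}.\]
\end{definition}

Adjointable maps are stable under composition. The notion is unchanged if $\gamma_P$ and $\gamma_Q$ are multiplied by units of $Z_{M,K}$ and $Z_{M',K}$, so it depends only on their divisors.

\begin{thm}\label{adj}
Suppose that $M$ is good. On either side, $\VV$ identifies $\cH(P,Q)$ with the module of $\Lambda$-linear maps $Z_M\to Z_{M'}$ whose extension to $K$ is adjointable.
\end{thm}

\begin{proof}
Let $f\in\cH(P,Q)$. By Proposition \ref{common}(1), for each $y$ we can write $m_Qyf=m_Pf^*(y)$. So $\VV f$ is adjointable. We prove injectivity and the converse in four steps.

\emph{Step 1: reduction to characteristic zero.} Let $d$ be as in Lemma \ref{sep}. It is regular by Proposition \ref{props}(1). By Proposition \ref{common}(2), precomposition with $d$ is therefore injective on $\cH(P,Q)$ and on $\cH(P,Q)\otimes k$.

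If $\VV f=0$, then $fys_P=0$ for all $y$. By \eqref{factor} we get $fd=0$, so $f=0$. Likewise, if $\VV f$ is divisible by $\varpi$, then so is $fd$, and hence so is $f$. Thus
\[\VV\colon\cH(P,Q)\longrightarrow\Hom_{Z_G}(Z_M,Z_{M'})\]
is injective, and its cokernel has no $\varpi$-torsion. It is therefore enough to show that every adjointable map lies in $\cH(P,Q)_K$.

We prove this for all $P$ and $Q$, good or not. From now on all rings and modules of morphisms are tensored with $K$. The argument above shows that $\VV$ is faithful on all the objects $A_P$. In particular all morphisms between them are $Z_G$-linear.

\emph{Step 2: localization.} By Proposition \ref{common}(2), $\cH(P,Q)$ is an iterated extension of reflexive modules over the normal ring $Z_G$. It is therefore reflexive. The module of adjointable maps is torsion-free. So it is enough to compare the two modules after base change to the strict henselization $D$ of $Z_G$ at a prime of height at most one.

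By Lemma \ref{rings}(2), this prime lies in the image of a cuspidal component $\Omega$ of some Levi subgroup $M_0$. Choose a geometric point $\xi$ of $\Omega$ above it. Extend the scalars of our category to $D$, and split idempotents. Each $A_P$ then decomposes according to the local factors of $Z_M\otimes_{Z_G}D$. For $M\supset M_0$, let $D_M$ be the factor determined by $\xi$, and let $A_P^\xi$ be the corresponding summand, so that $\VV A_P^\xi=D_M$. By Lemma \ref{rings}(2) and Proposition \ref{common}(3), each of the summands of any $A_Q$ is isomorphic to some $A_P^\xi$.

Call an ordered pair of summands \emph{full} if every adjointable map between their images under $\VV$ comes from a morphism. We must show that all pairs are full. Fullness depends only on the isomorphism classes of the two summands. It is clear when the source is $A_G$. It also holds when the target is $A_G$, since then $f(x)=t_P(f^*(1)x)$.

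\emph{Step 3: there are at most three isomorphism classes.} The stabilizer of $\Omega$ in $N_{W_G}(M_0)/W_{M_0}$ acts faithfully on $\fa_{M_0}$. Let $I_\xi$ be the subgroup which fixes the closure of $\xi$ pointwise. Then $D_M$ is the ring of invariants in $D_{M_0}$ of those elements of $I_\xi$ which come from $W_M$.

A non-trivial element of $I_\xi$ fixes a divisor of $\Omega$, so it acts on $\fa_{M_0}$ as an orthogonal reflection. It cannot fix a point lying on no root hyperplane. Its fixed hyperplane is therefore $\fa_{M_\alpha}$ for some $\alpha\in\Sigma(M_0)$, and the closure of $\xi$ is an orbit of $\widehat A_{M_\alpha}$.

Call $\alpha$ \emph{special} if the closure of $\xi$ is an orbit of $\widehat A_{M_\alpha}$. There is at most one pair $\pm\alpha$ of special roots. We have seen that $I_\xi$ has order at most two, and that a non-trivial element is the reflection in a special root. By Proposition \ref{props}(3), $\gamma_\beta$ is a unit at $\xi$ whenever $\beta$ is not special.

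Let $P_1\subset P$ have Levi factors $M_1\subset M$ containing $M_0$. Suppose that no special root occurs in the unipotent radical of $P_1\cap M$. Then $D_{M_1}=D_M$, and $\gamma_{P_1\cap M}$ is a unit in this ring by Proposition \ref{props}(2). The morphisms $I_P(s_{P_1\cap M})$ and $I_P(m_{P_1\cap M})$ give maps
\[A_P^\xi\longrightarrow A_{P_1}^\xi\longrightarrow A_P^\xi,\]
which $\VV$ sends to multiplication by $1$ and by $\gamma_{P_1\cap M}$. Since $\VV$ is faithful, both composites are units of $D_M$. Hence $A_P^\xi\simeq A_{P_1}^\xi$.

The parabolic subgroups containing $M_0$ correspond to the facets of the root arrangement in $\fa_{M_0}$. Two facets met consecutively along a line segment correspond to nested parabolic subgroups. If there is no special root, it follows that all $A_P^\xi$ are isomorphic to $A_G$, and we are done. Otherwise let $\pm\alpha$ be special. The isomorphism class of $A_P^\xi$ is then constant on each of the convex sets $\alpha>0$, $\alpha=0$ and $\alpha<0$. On the second it is $A_G$. Represent the other two by objects $A^+$ and $A^-$ attached to chambers, and put $D'=D_{M_0}$. Then $\VV A^\pm=D'$, and the corresponding linear forms are
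\[t^\pm(x)=\Tr_{D'/D}(u^\pm\gamma_{\pm\alpha}\,x),\qquad u^\pm\in D'^\times.\]

\emph{Step 4: the remaining pairs.} Suppose first that $I_\xi$ is trivial, so that $D'=D$. As $t^\pm$ takes values in $D$, neither of $\gamma_{\pm\alpha}$ has a pole at $\xi$. By Proposition \ref{props}(4) one of them, say $\gamma_{-\alpha}$, is a unit. As in Step 3, $A^-\simeq A_G$. The only pair left is $(A^+,A^+)$, and it is full because $\End_D(D')=D$.

Suppose now that $I_\xi$ has order two, so that $D'/D$ is a ramified quadratic extension of discrete valuation rings. By Proposition \ref{common}(3), the reflection gives $A^+\simeq A^-$. It also shows that $\gamma_\alpha$ and $\gamma_{-\alpha}$ have the same valuation $e$ in $D'$. We have $e\leq0$ by Proposition \ref{props}(4), and $e\geq-1$ because $t^+(D')\subset D$.

Again only the pair $(A^+,A^+)$ is left. Let $D^\sharp\supset D'$ be the dual lattice of $D'$ for the form $t^+(xy)$. The quotient $D^\sharp/D'$ has length $e+1$. An element of $\End_D(D')$ is adjointable exactly when it preserves $D^\sharp$. The endomorphisms of $A^+$ which factor through $A_G$ give the maps $x\mapsto y\,t^+(y'x)$ with $y,y'\in D'$, and these span $\Hom_D(D^\sharp,D')$.

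If $e=-1$, this is all of $\End_D(D')$. If $e=0$, an adjointable map acts on the line $D^\sharp/D'$ by a scalar. It therefore lies in $D\cdot\mathrm{id}+\Hom_D(D^\sharp,D')$. In both cases the pair is full.
\end{proof}

\begin{remark}
Take $G=\GL_2$ and $\ell\nmid q-1$. The unramified component of $R_T$ is $\Lambda[x_1^{\pm1},x_2^{\pm1}]$, and $\gamma_B=\pm(x_1-qx_2)/(x_1-x_2)$. The Demazure--Lusztig operator is adjointable, while the divided difference operator is not. The theorem recovers the polynomial representation of the affine Hecke algebra.
\end{remark}

\section{Categorical local Langlands in families}\label{secmain}

We now let the level grow. Each of $E_M$ and $R_M$ is a product of connected rings, and each factor occurs at a finite level. We have $\Gamma_M=\bigoplus e\Gamma_M$ and $\cO=\bigoplus e\cO$, where $e$ runs over the primitive idempotents.

\subsection{The main theorem}
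Let $\cM$ be a set of Levi subgroups $M$ with $\ell\nmid|\pi_1(\widehat M)_{\mathrm{tors}}|$. Assume that it is stable under $W_G$ and under passing to smaller Levi subgroups. We consider two hypotheses.
\begin{enumerate}
\item[(H1)] For $M\in\cM$ we are given isomorphisms of $\Lambda$-algebras $R_M\simeq E_M$, compatible with constant terms and with $W_G$.
\item[(H2)] For $M\in\cM$ and $\alpha\in\Sigma(M)$, Shahidi's local coefficient for $P_\alpha\subset M_\alpha$ and the function $\phi\mapsto\gamma(0,V_{P_\alpha}\circ\phi,\psi)$ have the same divisor on $\mathrm{Cusp}_M$.
\end{enumerate}
The second makes sense because $\mathrm{Cusp}_M$ is the part of $\Spec Z_{M,K}$ which comes from no smaller Levi subgroup, so (H1) identifies its two versions.

Let $\Lambda'$ be a Noetherian $\Lambda$-algebra and $L$ any Levi subgroup. Let $D_\cM(L)\subset D(\Rep_{\Lambda'}(L))$ be the localizing subcategory generated by the $i_P\Gamma_M\otimes\Lambda'$, for $P=MN\subset L$ with $M\in\cM$.

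\begin{thm}\label{main}
Assume (H1) and (H2). There are continuous, fully faithful functors
\[\Psi_L\colon D_\cM(L)\longrightarrow\IndCoh(\cX_{L,\Lambda'}),\]
which preserve compact objects and have the following properties.
\begin{enumerate}
\item For $P=MN\subset L$ with $M\in\cM$, there is an isomorphism $\Psi_L(i_P\Gamma_M\otimes\Lambda')\simeq\cS_P\otimes^{\mathbf L}\Lambda'$ which is linear over $E_M\simeq R_M$.
\item For $Q=L'N'\subset L$, there is an isomorphism $\Psi_L\circ i_Q\simeq\Eis_Q\circ\Psi_{L'}$.
\end{enumerate}
\end{thm}

Theorem \ref{C} is the case where $\cM$ contains all Levi subgroups.

\begin{proof}
Identify $E_M$ with $R_M$ for $M\in\cM$. By Lemma \ref{rings}(2) and (H1), this identifies the components of $\Spec E_{L,K}$ and $\Spec R_{L,K}$ which come from members of $\cM$, compatibly with constant terms.

Let $P=MN\subset L$ with $M\in\cM$. By (H2), Propositions \ref{aut} and \ref{gal}, and Proposition \ref{props}(2), the two versions of $\gamma_P$ have the same divisor after pullback to any cuspidal component. Since $\Spec Z_{M,K}$ is normal, their ratio is a unit of $Z_{M,K}$. So the two notions of adjointability agree. Theorem \ref{adj}, applied to $L$ on each side, now gives bijections
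\[\Hom(e\,i_P\Gamma_M,\ e'i_{P'}\Gamma_{M'})\simeq\Hom(e\cS_P,\ e'\cS_{P'})\]
for all primitive idempotents $e$ and $e'$. They are compatible with $\VV$, and hence with composition.

By Proposition \ref{geom}, $\RHom(e\cS_P,e'\cS_{P'})$ is concentrated in degree $0$ and flat over $\Lambda$. The same is true on the automorphic side, where the objects are finitely generated and projective. On both sides these complexes commute with $-\otimes^{\mathbf L}_\Lambda\Lambda'$, since $\Lambda'$ has a free resolution of length one over $\Lambda$. So the objects $e\,i_P\Gamma_M\otimes\Lambda'$ and the objects $e\cS_P\otimes^{\mathbf L}\Lambda'$ span dg categories which are quasi-equivalent to one and the same ordinary $\Lambda'$-linear category. Both families consist of compact objects. The localizing subcategory generated by either family is therefore the derived category of modules over this category. This defines $\Psi_L$ and proves (1).

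It is enough to prove (2) for $\Lambda'=\Lambda$. Let $A=e\,i_P\Gamma_M$ be a generator of $D_\cM(L')$. By transitivity, both $\Psi_Li_QA$ and $\Eis_Q\Psi_{L'}A$ are $Z_M$-linearly isomorphic to $e\cS_{PN'}$. By construction and Proposition \ref{common}(1), the image of either under $\VV$ is identified with $\VV A$, naturally in $A$. The resulting isomorphism between these two images is $Z_M$-linear, so it is given by a unit of $eZ_M$. It therefore lifts to an isomorphism $\Psi_Li_QA\simeq\Eis_Q\Psi_{L'}A$. Since $\VV$ is faithful, these lifts are natural in $A$. Since the mapping complexes are concentrated in degree $0$, they extend to an isomorphism of continuous functors.
\end{proof}

\subsection{General linear groups}\label{secGL}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\cM$ be the set of all Levi subgroups of $\GL_n$. By \cite{H1,H2,HM} there are isomorphisms $R_M\simeq E_M$ which induce the semisimple local Langlands correspondence on $K$-points. We use $\sqrt q$ to pass to its unitary normalization. This correspondence is compatible with normalized induction and with permutation of the blocks, and the rings are reduced and flat. So (H1) holds.

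The local coefficient of $\tau_1\otimes\tau_2$, for $\GL_a\times\GL_b\subset\GL_{a+b}$, is the Rankin--Selberg factor $\gamma(0,\tau_1\times\tau_2^\vee,\psi)$ up to sign \cite{Sh84}. The local Langlands correspondence preserves this factor. So (H2) holds.

We claim that $D_\cM(L)$ is the whole derived category. Let $Y$ be a non-zero smooth representation of $L$, and choose $P$ minimal with $r_{\overline P}Y\neq0$. Then $r_{\overline P}Y$ is a non-zero cuspidal representation of a product of general linear groups. By the theory of derivatives \cite[III.1]{Vig}, it has non-zero Whittaker coinvariants. Hence $\Hom(i_P\Gamma_M,Y)=\Hom(\Gamma_M,r_{\overline P}Y)\neq0$. So the $i_P\Gamma_M\otimes\Lambda'$ are projective generators, which proves the claim. Theorem \ref{main} now gives the functors and properties (1)--(3).

For uniqueness, take $\Lambda'=\Lambda$ and work over one connected component of $E_G\simeq R_G$. Let $(\Psi'_M)$ satisfy (2) and (3). These give $Z_M$-linear isomorphisms $\Psi'_G(i_P\Gamma_M)\simeq\cS_P$. Write $\Psi'_G(s_P)=x's_P$ and $\Psi'_G(m_P)=m_Py'$, with $x',y'\in Z_M$. Applying $\Psi'_G$ to the definition of $t_P$, we find
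\[\gamma_P^{\mathrm{aut}}=x'y'\,\gamma_P^{\mathrm{Gal}}.\]
The same identity holds for $\Psi_G$, and there the two factors are units, because $\Psi_G$ is fully faithful. Hence $x'y'$ is a unit. After rescaling the isomorphism $\Psi'_G(i_P\Gamma_M)\simeq\cS_P$ we may assume that $x'=1$. Then $\VV\Psi'_G(f)=\VV f=\VV\Psi_G(f)$ for every morphism $f$ between generators, so $\Psi'_G(f)=\Psi_G(f)$. As in the proof of Theorem \ref{main}, it follows that $\Psi'_G\simeq\Psi_G$.
\end{proof}

\subsection{Principal series}\label{secPS}

\begin{proof}[Proof of Theorem \ref{B}]
Take $\cM=\{T\}$, which is allowed for every $\ell$. Hypothesis (H1) is the integral form of the Langlands correspondence for tori \cite[IX.6]{FS}. Hypothesis (H2) is the computation of the local coefficients of principal series by Keys--Shahidi \cite[\S3]{KS}. Since $\Gamma_T=C_c^\infty(T,\Lambda)$, we have $i_B\Gamma_T\simeq C_c^\infty(U\backslash G,\Lambda)$. Theorem \ref{main} gives the first statement.

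Let $G$ be unramified. The tame part of $R_T$ corresponds to the depth zero summand $\Lambda[T/T_{0+}]$ of $\Gamma_T$. By \cite[3.6, 6.2, 6.3]{Dat09}, $i_B\Lambda[T/T_{0+}]\simeq\Lambda[G/I^+]$. This gives the second statement.
\end{proof}

\end{document}
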